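\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Wiener's criterion for hypoelliptic diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

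\begin{abstract}
A necessary and sufficient condition is given for a point to be regular for an arbitrary Borel set, for every diffusion in dimension at least two whose generator satisfies H\"ormander's condition, drift included. The condition is the divergence of Wiener's series, formed from the level sets of the Green function. It characterizes regular points for all equations with polynomial drift and additive noise, hypoelliptic or not, and it extends the theorems of Evans and Gariepy for the heat equation and of Garofalo for Kolmogorov equations. The proof rests on interior estimates and uses no Harnack inequality or formula for the Green function. It also yields the criterion for divergence form parabolic equations with bounded measurable coefficients.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the sets that are entered instantaneously by the solution of
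\begin{align}
\label{eqn:SDE}
dX_t=V_0(X_t)\,dt+\sum_{i=1}^m V_i(X_t)\circ dB^i_t,\qquad X_0=0,
\end{align}
where $V_0,\ldots,V_m$ are smooth vector fields on an open set $D\subset\RR^n$ containing $0$ and $B_t$ is a standard Brownian motion. The generator is $L=\frac12\sum_{i=1}^m V_i^2+V_0$. The noise may be very degenerate. We ask only for \emph{H\"ormander's condition} \cite{Hor}: the Lie algebra generated by $V_0,\ldots,V_m$ spans $\RR^n$ at each point of $D$. One coordinate may be time, so evolution operators are included. A motivating class of equations is
\begin{align}
\label{eqn:poly}
dX_t=P(X_t)\,dt+\sigma\,dB_t,\qquad X_0=0,
\end{align}
with $P$ polynomial and $\sigma$ a constant, possibly singular, matrix.

For a Borel set $A$, let $\xi_A=\inf\{t>0:X_t\in A\}$. The origin is called \emph{regular} for $A$ if $\PP\{\xi_A=0\}=1$. By Blumenthal's zero-one law, the only alternative is that this probability vanishes. When $A$ is the complement of a domain, regularity decides whether the solution of the Dirichlet problem for $L$ attains its boundary value at $0$.

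F\"oldes and Herzog \cite[Theorem 8.1]{FH} gave a sufficient condition for regularity in the setting of \eqref{eqn:poly}. They assume that the system is noise propagating, which provides a small-time rescaling, and that $A$ is locally the region above a continuous graph. They prove regularity when all the rescaled copies of $A$ contain one fixed open set that a limiting control system can reach. This is a cone condition. Like the cone conditions of \cite{Kog}, it cannot decide cusps and it cannot prove irregularity. Complete answers are known in special geometries, for instance for the iterated integrals of Brownian motion and a class of boundaries \cite{Lac}, and for kinetic equations in $C^{3,1}$ domains \cite{RR}.

The model for a general answer is Wiener's criterion \cite{Wie}. With $G$ the Green function, $\Cp$ the associated capacity and $\lambda>1$, it says that $0$ is regular for $A$ exactly when
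\begin{align}
\label{eqn:series}
\sum_{k\geq0}\lambda^k\Cp\big(A\cap\{\lambda^k\leq G(0,\cdot)<\lambda^{k+1}\}\big)=\infty.
\end{align}
For sums of squares, where $G$ is comparable to a function of a distance and the volume of balls, a Wiener criterion is proved in \cite{NS}; see \cite{Han} for an abstract version. Once the drift matters, $G(0,\cdot)$ may vanish or decay exponentially arbitrarily near the pole, and the problem is harder. For the heat equation, necessity of \eqref{eqn:series} is due to Lanconelli \cite{Lan} and sufficiency to Evans and Gariepy \cite{EG}. Their theorem was extended to parabolic operators with smooth \cite{GL} and $C^1$-Dini \cite{FGL} coefficients, and to the Heisenberg group \cite{GS}. For homogeneous Kolmogorov operators \cite{KLT} and for evolution operators with Gaussian bounds \cite{TU}, there are tests of Landis type, which use potentials and the sparser levels $\lambda^{k\log k}$.

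The closest result to ours is the recent theorem of Garofalo \cite{Gar}, who proved \eqref{eqn:series} for evolution operators with constant diffusion matrix and \emph{linear} drift. As in \cite{EG}, the main step there is a strong Harnack inequality on the level sets of the explicit Gaussian kernel. For parabolic equations with measurable coefficients, Jung, Kim and Lee \cite{JKL} obtained a necessary condition and a sufficient condition, which agree when the exponents in the two Gaussian bounds do.

We prove that \eqref{eqn:series} characterizes regularity for \emph{every} operator satisfying H\"ormander's condition with $n\geq2$, and for every Borel set (Theorem~\ref{thm:main}). In fact, the probability of hitting a small set is comparable to its Wiener sum, truncated at $1$. This settles the regular point problem for every equation of the form \eqref{eqn:poly}, with no assumption on $P$, $\sigma$ or $A$ (Theorem~\ref{thm:poly}). The same proof gives \eqref{eqn:series} for divergence form parabolic equations with bounded measurable coefficients (Theorem~\ref{thm:rough}).

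The new ingredient is Proposition~\ref{prop:down}. It says that a path started at $x$ is unlikely to reach, at a nearby scale, a point where $G(0,\cdot)$ is much smaller than $G(0,x)$. Indeed, if this were likely from $x$, it would be likely from a whole ball around $x$, by H\"older continuity. The occupation measure of the process would then carry more mass from that ball into the target than the target can hold. The losses at different scales are summable because a solution which oscillates at one scale must grow at the larger ones. Given this estimate, we separate the level sets into sparse families and show that hitting events overlap little, as in the classical proofs \cite{EG,Lam}.

Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:main} we state the criterion and the local estimates on which it depends. Section~\ref{sec:levels} derives the criterion from these estimates, and Section~\ref{sec:verify} verifies them. Section~\ref{sec:practical} contains the application to \eqref{eqn:poly}, a volume test, a rate of convergence at regular points and an example with a sharp threshold.

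\section{Notation and Terminology}
\label{sec:notation}

Throughout, $X_t$, $0\leq t<\zeta$, is a strong Markov process in $D$ with continuous paths, killed on leaving all compact subsets of $D$. Its law when started at $z$ is $\PP_z$. For a Borel set $E$ and an open set $\Omega\subset D$, let
\begin{gather*}
T_E=\inf\{t\geq0:X_t\in E\},\qquad \tau_\Omega=T_{D\setminus\Omega}\wedge\zeta,\qquad h_E(z)=\PP_z\{T_E<\zeta\},\\
G_\Omega f(z)=\EE_z\int_0^{\tau_\Omega}f(X_t)\,dt,\qquad Gf=G_Df.
\end{gather*}
We write $|E|$ for Lebesgue measure and $\F(E)$ for the bounded, nonnegative Borel functions vanishing off $E$. Positive constants $C,c$ may change from line to line, and $\asymp$ means that a ratio lies between two such constants.

\begin{definition}
We call $X$ \emph{transient} if $G\one_K$ is bounded for each compact $K\subset D$ and, almost surely, the path leaves each such $K$ for good before time $\zeta$. We say that $X$ \emph{has a Green function} if, for each $z\in D$, the measure $E\mapsto G\one_E(z)$ has a density $G(z,\cdot)$ which is continuous on $D\setminus\{z\}$. We then put $u=G(0,\cdot)$.
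\end{definition}

For \eqref{eqn:SDE}, the second requirement in the definition of transience follows from the first: each visit to $K$ starts a stay in a compact neighborhood of $K$ whose mean length is bounded below. Under H\"ormander's condition, transience can always be arranged by shrinking $D$ (see Section~\ref{sec:hor}), which does not affect regularity. It holds for any $D$ if one coordinate is time.

In the rest of this section, $X$ is transient and has a Green function. For $U$ open and relatively compact in $D$, set
\begin{align*}
\Cp(U)=\sup\Big\{\int f\,dy: f\in\F(U),\ Gf\leq1\text{ on }D\Big\}.
\end{align*}
The capacity of a compact set is the infimum over its open neighborhoods, and that of a Borel set is the supremum over its compact subsets. The two definitions agree on open sets. Fix $\lambda>1$ and define
\begin{align*}
A_k=\{y\in A\setminus\{0\}:\lambda^k\leq u(y)<\lambda^{k+1}\},\qquad \W(A)=\sum_{k\in\Z}\lambda^k\Cp(A_k).
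\end{align*}

We use two standard facts about hitting probabilities. First, $h_E(z)$ is the supremum of $h_K(z)$ over compact $K\subset E$ \cite[Section I.10]{BG}. Second, by transience and continuity of paths, $h_{U_j}\downarrow h_K$ when open neighborhoods $U_j$ shrink to a compact set $K$. The next two lemmas are also classical, and we include their short proofs.

\begin{lemma}
\label{lem:pen}
Let $U\subset\Omega\subset D$ be open, with $U$ relatively compact in $D$.
\begin{itemize}
\item[(i)] There are $f_k\in\F(U)$ with $G_\Omega f_k(z)\uparrow\PP_z\{T_U<\tau_\Omega\}$ for all $z$.
\item[(ii)] If $f\geq0$ is bounded with compact support in $D$, there are $f'_k\in\F(U)$ with $Gf'_k\leq Gf$ and $Gf'_k(z)\uparrow\EE_z[Gf(X_{T_U});T_U<\zeta]$ for all $z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a_t=\int_0^t\one_U(X_s)\,ds$. Then $a_\zeta<\infty$, we have $a_t>0$ exactly when $t>T_U$, and
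\[
1-e^{-ka_t}=\int_0^tk\one_U(X_s)e^{-k(a_t-a_s)}\,ds.
\]
By the Markov property, $w_k(z)=\EE_z[1-e^{-ka_{\tau_\Omega}}]$ satisfies $w_k=G_\Omega(k\one_U(1-w_k))$. Likewise $w_k'(z)=\EE_z\int_0^\zeta(1-e^{-ka_t})f(X_t)\,dt$ satisfies $w_k'\leq Gf$ and $w_k'=G(k\one_U(Gf-w_k'))$. Let $k\to\infty$.
\end{proof}

\begin{lemma}
\label{lem:cap}
Let $E\subset D\setminus\{z\}$ be Borel, and suppose $a\leq G(z,\cdot)\leq b$ on $E$, where $a\geq0$ and $b>0$. Then
\begin{align}
\label{eqn:caphit}
a\Cp(E)\leq h_E(z)\leq b\Cp(E).
\end{align}
\end{lemma}

\begin{proof}
Suppose first that $E$ is open and relatively compact. If $f\in\F(E)$ and $Gf\leq1$, then $a\int f\leq Gf(z)=\EE_z[Gf(X_{T_E});T_E<\zeta]\leq h_E(z)$. Conversely, Lemma~\ref{lem:pen}(i) gives $h_E(z)=\lim Gf_k(z)\leq b\Cp(E)$. Continuity of $G(z,\cdot)$ and the two facts above extend \eqref{eqn:caphit} to compact sets and then to Borel sets.
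\end{proof}

\section{Wiener's criterion and the local estimates}
\label{sec:main}

Our main result is the following.

\begin{theorem}[Wiener's criterion]
\label{thm:main}
Suppose that $n\geq2$, that H\"ormander's condition holds in $D$, and that the solution of \eqref{eqn:SDE} is transient. Then it has a Green function, and for each $\lambda>1$:
\begin{itemize}
\item[(i)] There are $c>0$ and a neighborhood of $0$ such that every Borel subset $A$ of this neighborhood with $0\notin A$ satisfies
\begin{align}
\label{eqn:twosided}
c\min\{1,\W(A)\}\leq h_A(0)\leq\lambda\W(A).
\end{align}
\item[(ii)] If $A$ is a Borel set which is relatively compact in $D$, then $0$ is regular for $A$ if and only if $\sum_{k\geq0}\lambda^k\Cp(A_k)=\infty$.
\end{itemize}
\end{theorem}

Regularity is a local property, so relative compactness is no restriction. The case $n=1$ must be excluded, since a one-dimensional diffusion hits points.

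\begin{remark}
\label{rem:pde}
For a bounded open set $\mathscr{U}$ with $0\in\partial\mathscr{U}$, regularity of $0$ for the complement of $\mathscr{U}$ is the same as regularity in the sense of Perron and Wiener; see \cite[Chapters VI--VII]{BH}. The capacity in \cite{EG,Gar} is defined with measures instead of densities. It is the mass of the equilibrium measure, so it also satisfies \eqref{eqn:caphit}, and the resulting series is comparable to ours. Thus part (ii) contains the Wiener criteria of those papers. If $\Gamma$ is the fundamental solution of an evolution operator, the process runs backward in time and $u=\Gamma(0;\cdot)$.
\end{remark}

The proof uses only the properties collected in the next definition. There, $d$ is a metric on a neighborhood of $0$ which induces the usual topology, and $B(x,r)$ denotes its open balls.

\begin{definition}
\label{def:local}
A transient process with a Green function \emph{satisfies the local estimates} if there are such a metric $d$ and constants $r_0,N,C>0$, $\alpha\in(0,1]$, $\theta\in(0,\frac12]$ with the following properties. The set $\{y:d(0,y)\leq2r_0\}$ is compact, and for all $x\in B(0,r_0)$ and $0<r\leq r_0$:
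\begin{itemize}
\item[(A1)] $|B(x,r)|\leq C(r/s)^N|B(x,s)|$ for $0<s\leq r$.
\item[(A2)] $\EE_z\tau_{B(x,r)}\leq Cr^2$ for all $z$.
\item[(A3)] If $0\leq g\leq1$ is Borel and $h(z)=\EE_zg(X_{\tau_{B(x,r)}})$, then $|h(y)-h(x)|\leq C(d(x,y)/r)^\alpha$ for $y\in B(x,r)$.
\item[(A4)] If $z\notin B(x,r)$, $w=G(z,\cdot)$ and $\bar w$ is the average of $w$ over $B(x,r)$, then
\[
w(x)\leq C\bar w\quad\text{and}\quad|w(y)-w(x)|\leq C(d(x,y)/r)^\alpha\bar w\quad\text{for }y\in B(x,\theta r).
\]
\item[(A5)] If $f\in\F(B(x,\theta r))$ and $G_{B(x,r)}f\leq1$, then $\int f\leq Cr^{-2}|B(x,r)|$.
\item[(A6)] If $f,f'\in\F(B(0,r_0))$ and $Gf'\leq Gf$ on $D$, then $\int f'\leq C\int f$.
\item[(A7)] $\Cp(B(0,s))\to0$ as $s\to0$.
\end{itemize}
\end{definition}

Theorem~\ref{thm:main} is a consequence of the next two results, proved in Sections~\ref{sec:levels} and~\ref{sec:hor} respectively.

\begin{theorem}
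\label{thm:abstract}
Conclusions \emph{(i)} and \emph{(ii)} of Theorem~\ref{thm:main} hold for every process satisfying the local estimates.
\end{theorem}

\begin{proposition}
\label{prop:hor}
Under the hypotheses of Theorem~\ref{thm:main}, the solution of \eqref{eqn:SDE} has a Green function and satisfies the local estimates.
\end{proposition}

\section{Crossing the level sets of the Green function}
\label{sec:levels}

Throughout this section, $X$ satisfies the local estimates. We need to control paths which visit two widely separated levels of $u$. There is one estimate for each order of the visits.

\begin{proposition}[From high levels to low levels]
\label{prop:down}
For each $\epsilon>0$ there are $\delta,r_*>0$ with the following property. If $x\in B(0,r_*)\setminus\{0\}$ and $K\subset D\setminus\{0\}$ is a compact set on which $u<\delta u(x)$, then
\[
h_K(x)\leq h_K(0)+\epsilon.
\]
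\end{proposition}

\begin{proposition}[From low levels to high levels]
\label{prop:up}
There is $C_*>0$ with the following property. If $K,K'\subset B(0,r_0)\setminus\{0\}$ are compact, $u\leq a$ on $K'$ and $u\geq b$ on $K$, where $a,b>0$, then
\[
\PP_0\{X\text{ visits }K'\text{ and later }K\}\leq C_*\frac ab\,h_K(0).
\]
\end{proposition}

\subsection{Proofs of the crossing estimates}
Proposition~\ref{prop:down} rests on two lemmas. The first uses the familiar decomposition of a path into cycles between two sets.

\begin{lemma}
\label{lem:cycle}
Let $x\in B(0,r_0)$, $0<\rho\leq r_0$ and $\Omega=B(x,\rho)$. Let $U\subset B(x,\theta\rho)\setminus\{0\}$ be an open set on which $u\leq a$. Then for every compact $K\subset\Omega$,
\begin{align}
\label{eqn:cycle}
\inf_{z\in K}\PP_z\{T_U<\tau_\Omega\}\int_Ku\,dy\leq Ca\,|\Omega|.
\end{align}
\end{lemma}

\begin{proof}
Let $\sigma_1=T_K$. Inductively, let $\sigma_i'$ be the first exit from $\Omega$ after $\sigma_i$, and let $\sigma_{i+1}$ be the first entrance into $K$ after $\sigma'_i$. Define a measure on $K$ by
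\[
\nu=\sum_{i\geq1}\PP_0\{X_{\sigma_i}\in\cdot\,,\ \sigma_i<\zeta\}.
\]
The intervals $[\sigma_i,\sigma_i')$ are disjoint and contain all times at which $X_t\in K$. Hence the strong Markov property and (A2) give, for all $f\geq0$,
\begin{align}
\label{eqn:nu}
\int G_\Omega f\,d\nu\leq\int uf\,dy\qquad\text{and}\qquad\int_Ku\,dy=\int G_\Omega\one_K\,d\nu\leq C\rho^2\nu(K).
\end{align}
Take $f_k\in\F(U)$ as in Lemma~\ref{lem:pen}(i). By (A5), $\int uf_k\leq Ca\rho^{-2}|\Omega|$. By monotone convergence in the first part of \eqref{eqn:nu},
\[
\nu(K)\inf_{z\in K}\PP_z\{T_U<\tau_\Omega\}\leq Ca\rho^{-2}|\Omega|.
\]
Combining this with the second part of \eqref{eqn:nu} proves \eqref{eqn:cycle}.
\end{proof}

\begin{lemma}
\label{lem:near}
Let $0<r=d(0,x)<R\leq\theta r_0/2$, $u(x)>0$ and $0<\delta\leq\frac12$. Put $U=\{y\in D\setminus\{0\}:u(y)<\delta u(x)\}$. Then
\begin{align}
\label{eqn:near}
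\PP_x\{T_U<\tau_{B(x,R)}\}\leq C(R/r)^\alpha\delta^\beta,\qquad\text{where }\beta=\frac{\alpha}{N+2\alpha}.
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: growth of $u$.} Let $\rho_0>0$ be the largest number in $(0,r]$ such that $u>u(x)/2$ on $B(x,\rho_0)$. We claim that
\begin{align}
\label{eqn:growth}
\int_{B(x,s)}u\,dy\geq c\,(s/\rho_0)^\alpha u(x)\,|B(x,s)|\qquad\text{for }0<s\leq r.
\end{align}
Since $0\notin B(x,s)$, we may apply (A4) to $u$ on this ball. If $\rho_0\geq\theta s$, the claim follows from the first inequality in (A4). If $\rho_0<\theta s$, then $\rho_0<r$, so by compactness there is $y$ with $d(x,y)=\rho_0$ and $u(y)\leq u(x)/2$. The second inequality in (A4), at this $y$, gives the claim.

\emph{Step 2: a single scale.} Let $\rho_j=2^j\rho_0$ and fix $j\geq0$ with $\rho_j<R$. Write $\tau_j=\tau_{B(x,\rho_j)}$ and set
\begin{gather*}
U_j=U\cap B(x,2\rho_j),\qquad\Omega_j=B(x,2\rho_j/\theta),\\
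g_j(z)=\PP_z\{T_{U_j}<\tau_{\Omega_j}\},\qquad h_j(z)=\EE_zg_j(X_{\tau_j}),\qquad q_j=h_j(x).
\end{gather*}
By the strong Markov property, $h_j\leq g_j$ on $B(x,\rho_j)$, and
\begin{align}
\label{eqn:qj}
\PP_x\{X_t\in U\text{ for some }t\in[\tau_j,\tau_{j+1})\}\leq q_j.
\end{align}
Suppose $q_j>0$, and let $s=c_1q_j^{1/\alpha}\min\{\rho_j,r\}$. If the constant $c_1\in(0,1)$ is small enough, (A3) shows that $g_j\geq h_j\geq q_j/2$ on $K=\{y:d(x,y)\leq s\}$. Lemma~\ref{lem:cycle}, applied with $\Omega_j$, $U_j$ and $a=\delta u(x)$, now gives
\[
q_j\int_{B(x,s)}u\,dy\leq C\delta u(x)|\Omega_j|.
\]
Using \eqref{eqn:growth} on the left and (A1) on the right, we obtain
\[
q_j\,(s/\rho_0)^\alpha(s/\rho_j)^N\leq C\delta.
\]
Here $s/\rho_0=2^js/\rho_j$ and $s/\rho_j\geq c_1q_j^{1/\alpha}r/R$. Therefore
\[
q_j^{\,2+N/\alpha}\leq C(R/r)^{N+\alpha}\,2^{-j\alpha}\delta.
\]
Since $2+N/\alpha=1/\beta$ and $(N+\alpha)\beta\leq\alpha$, this gives $q_j\leq C(R/r)^\alpha2^{-j\alpha\beta}\delta^\beta$.

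\emph{Step 3: summation.} The ball $B(x,\rho_0)$ misses $U$. So a visit to $U$ before $\tau_{B(x,R)}$ occurs during $[\tau_j,\tau_{j+1})$ for some $j\geq0$ with $\rho_j<R$. Summing \eqref{eqn:qj} over these $j$ gives \eqref{eqn:near}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:down}]
We may assume $u(x)>0$, since otherwise $K$ is empty. Let $r=d(0,x)$ and $R=\Lambda r$, where $\Lambda>1$ and $\Lambda r_*\leq\theta r_0/2$. The function $h(z)=\EE_zh_K(X_{\tau_{B(x,R)}})$ is the probability of visiting $K$ at or after the exit from $B(x,R)$. Thus $h(0)\leq h_K(0)$. As $0\in B(x,R)$, (A3) gives $h(x)\leq h_K(0)+C\Lambda^{-\alpha}$. Visits before the exit are controlled by Lemma~\ref{lem:near}, so
\[
h_K(x)\leq h_K(0)+C\Lambda^{-\alpha}+C\Lambda^\alpha\delta^\beta.
\]
Choose first $\Lambda$ large, and then $\delta$ and $r_*$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:up}]
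Take open neighborhoods $U\supset K$ and $U'\supset K'$ in $B(0,r_0)\setminus\{0\}$ with $u\geq b/2$ on $U$ and $u\leq2a$ on $U'$. Let $f\in\F(U)$ satisfy $Gf\leq h_U$. Then $\int f\leq(2/b)Gf(0)\leq(2/b)h_U(0)$. Let $f_k'\in\F(U')$ be given by Lemma~\ref{lem:pen}(ii). By (A6),
\[
Gf_k'(0)\leq2a\int f_k'\leq Ca\int f\leq C\frac ab\,h_U(0).
\]
Let $k\to\infty$, and then let $Gf\uparrow h_U$ as in Lemma~\ref{lem:pen}(i). We obtain
\[
\EE_0[h_U(X_{T_{U'}});T_{U'}<\zeta]\leq C\frac ab\,h_U(0).
\]
The left side dominates the probability in the statement. Finally, shrink $U$ to $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:abstract}}
\emph{Part} (i). Let $\delta$ and $r_*\leq r_0$ be given by Proposition~\ref{prop:down} with $\epsilon=\frac14$. By (A7), we may assume that $B(0,r_*)$ has finite capacity. Let $A\subset B(0,r_*)\setminus\{0\}$. Lemma~\ref{lem:cap} gives
\begin{align}
\label{eqn:shell}
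\lambda^k\Cp(A_k)\leq h_{A_k}(0)\leq\lambda^{k+1}\Cp(A_k),
\end{align}
and, on letting $b\to0$ there, $h_{A\cap\{u=0\}}(0)=0$. The upper bound in \eqref{eqn:twosided} follows.

For the lower bound we may assume $h_A(0)\leq\frac14$. Choose an integer $M$ with $\lambda^{1-M}\leq\min\{\delta,1/(4C_*)\}$. Let $J\subset\Z$ be a finite subset of one residue class modulo $M$. For $k\in J$, take a compact set $K_k\subset A_k$ and put
\[
K_k'=\bigcup_{l\in J,\ l<k}K_l,\qquad H_k=\{X\text{ visits }K_k\text{ but never }K'_k\}.
\]
We have $u\geq\lambda^k$ on $K_k$ and $u<\lambda^{k+1-M}$ on $K_k'$. By Proposition~\ref{prop:down}, $h_{K_k'}\leq h_A(0)+\frac14\leq\frac12$ on $K_k$. Hence the $\PP_0$-probability of visiting $K_k$ and later $K_k'$ is at most $\frac12h_{K_k}(0)$. By Proposition~\ref{prop:up}, the probability of visiting $K_k'$ and later $K_k$ is at most $\frac14h_{K_k}(0)$. Therefore
\[
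\PP_0(H_k)\geq\tfrac14h_{K_k}(0).
\]
The events $H_k$ are disjoint and each implies a visit to $A$, so $\sum_{k\in J}h_{K_k}(0)\leq4h_A(0)$. Take the supremum over the sets $K_k$ and $J$, sum over the residue classes, and use \eqref{eqn:shell}. This gives $\W(A)\leq4Mh_A(0)$.

\emph{Part} (ii). By Lemma~\ref{lem:cap} and (A7), $h_{\{0\}}(z)=0$ for $z\neq0$. The occupation measure has a density, so $\PP_0\{X_t=0\}=0$ for almost every $t$. By the Markov property, the process started at $0$ almost surely never returns there. We may thus assume $0\notin A$.

Suppose the series converges. Splitting $A\cap B(0,r)$ at the level $\lambda^{k_0}$ and using Lemma~\ref{lem:cap},
\[
h_{A\cap B(0,r)}(0)\leq\lambda\sum_{k\geq k_0}\lambda^k\Cp(A_k)+\lambda^{k_0}\Cp(B(0,r)).
\]
The right side is less than $1$ if we choose first $k_0$ large and then $r$ small. Hence $0$ is not regular.

Conversely, suppose that $\xi_A>0$ almost surely. After time $\xi_A$ the path never visits $0$, and it eventually leaves a neighborhood of $0$ for good. So it stays at a positive distance from $0$, and $h_{A\cap B(0,r)}(0)\to0$ as $r\to0$. By part (i), $\W(A\cap B(0,r))<\infty$ for some $r>0$. The function $u$ is bounded on $A\setminus B(0,r)$, so $A_k\subset B(0,r)$ for all large $k$. Each of the remaining terms with $k\geq0$ is at most $1$, by Lemma~\ref{lem:cap}. Hence the series converges. \qed

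\section{Verification of the local estimates}
\label{sec:verify}

\subsection{H\"ormander operators}
\label{sec:hor}
Write $L=\frac12\sum a^{jk}\partial_j\partial_k+b\cdot\nabla$, and let $L^*$ be its formal adjoint. Then
\begin{align}
\label{eqn:adjoint}
L^*=\tfrac12\sum_{i=1}^mV_i^2-V_0+\sum_{i=1}^m(\dv V_i)V_i+c_0
\end{align}
for a smooth function $c_0$. Both $L$ and $L^*$ are hypoelliptic \cite{Hor}. H\"ormander's condition prevents all of $V_0,\ldots,V_m$ from vanishing at one point. Consequently
\begin{align}
\label{eqn:barrier}
\psi(y)=b(0)\cdot y+|y|^2\qquad\text{satisfies}\qquad L\psi(0)=|b(0)|^2+\tr a(0)>0.
\end{align}
By Dynkin's formula, the mean exit time from a small ball around $0$ is bounded. So the process killed on leaving such a ball is transient, as claimed in Section~\ref{sec:notation}.

We rely on two published results. Give $V_1,\ldots,V_m$ weight $1$ and $V_0$ weight $2$. Let $Z_1,\ldots,Z_q$ list these fields and their iterated commutators of total weight $d_j\leq\kappa$, where $\kappa\geq2$ is so large that they span near $0$. Let $d(x,y)$ be the infimum of those $r$ for which $x$ and $y$ are joined in unit time by a path with $\dot\gamma=\sum_ja_j(t)r^{d_j}Z_j(\gamma)$ and $\sum_ja_j^2\leq1$. Near $0$, this is a metric inducing the usual topology. Let $\BB$ be the Euclidean unit ball.

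\begin{theorem}[Nagel, Stein and Wainger \cite{NSW}; see {\cite[Section 7.1]{SS}} for this form]
\label{thm:NSW}
Uniformly for $x$ near $0$ and small $r>0$,
\begin{align}
\label{eqn:volume}
|B(x,r)|\asymp\max_{j_1,\ldots,j_n}r^{d_{j_1}+\cdots+d_{j_n}}|\det(Z_{j_1},\ldots,Z_{j_n})(x)|.
\end{align}
Moreover, there is a diffeomorphism $\Phi=\Phi_{x,r}$ of $\BB$ onto an open subset of $B(x,r)$, with $\Phi(0)=x$ and $|\det D\Phi|\asymp|B(x,r)|$, such that the pullbacks $\Phi^*(r^{d_j}Z_j)$ are uniformly bounded in each $C^k(\BB)$ and, at each point of $\BB$, some $n$ of them have determinant at least $c$ in absolute value.
\end{theorem}

\begin{theorem}[H\"ormander \cite{Hor}, Kohn \cite{Koh}; see {\cite[Appendix B]{CHT}} for the uniformity]
\label{thm:sub}
Consider a family of operators $\mathcal L=\frac12\sum_{i=1}^mY_i^2+Y_0+c_0$ on $\BB$ whose coefficients are bounded in each $C^k(\BB)$. Suppose that at each point some $n$ commutators of $Y_0,\ldots,Y_m$ of length at most $\kappa$ have determinant at least $c$ in absolute value, with $\kappa$ and $c$ fixed. Then all solutions of $\mathcal Lw=0$ in $\BB$ satisfy
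\[
\|w\|_{C^1(\frac12\BB)}\leq C\|w\|_{L^1(\BB)},
\]
with $C$ uniform over the family.
\end{theorem}

The last statement is the usual consequence of the subelliptic estimate $\|\eta w\|_{H^{s+\epsilon}}\leq C(\|\eta'\mathcal Lw\|_{H^s}+\|\eta'w\|_{H^s})$ for nested cutoffs $\eta,\eta'$, iterated from some $s<-n/2$.

By \eqref{eqn:volume}, $|B(0,r)|\asymp r^Q$ for an integer $Q\geq n$, the \emph{homogeneous dimension} at $0$. When $n\geq2$, we have $Q\geq3$ unless $n=2$ and $L$ is elliptic at $0$.

The next lemma connects the probabilistic objects with the equations.

\begin{lemma}
\label{lem:weak}
Assume the hypotheses of Theorem~\ref{thm:main}.
\begin{itemize}
\item[(i)] $X$ has a Green function, and $G(z,\cdot)$ is a smooth solution of $L^*w=0$ in $D\setminus\{z\}$.
\item[(ii)] If $\Omega\subset D$ is open and $f\geq0$ is bounded with compact support in $D$, then $L(G_\Omega f)=-f$ in $\Omega$ in the sense of distributions.
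\item[(iii)] The function $h$ in \emph{(A3)} is a smooth solution of $Lh=0$ in $B(x,r)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\mu(E)=G\one_E(z)$. It\^o's formula and transience give $\int L\chi\,d\mu=-\chi(z)$ for $\chi\in C_c^\infty(D)$. By hypoellipticity, $\mu$ has a smooth density off $z$. To exclude an atom at $z$, let $p(y)=|y-z|^2$ if $a(z)\neq0$, and $p(y)=V_0(z)\cdot(y-z)$ otherwise. In the second case $|a(y)|\leq C|y-z|^2$. In both cases $Lp(z)>0$. Take $\chi_\epsilon(y)=p(y)\eta((y-z)/\epsilon)$ with $\eta$ a cutoff equal to $1$ near $0$. Then $\int L\chi_\epsilon\,d\mu=0$, while $L\chi_\epsilon\to Lp(z)\one_{\{z\}}$ boundedly. Hence $\mu(\{z\})=0$.

(ii) Let $w=G_\Omega f$ and $\chi\in C_c^\infty(\Omega)$. Choose an open $\Omega'$, relatively compact in $\Omega$, containing the support of $\chi$, and let $\tau'=\tau_{\Omega'}$. Then
\begin{align}
\label{eqn:mart}
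w(z)=\EE_z\Big[w(X_{t\wedge\tau'})+\int_0^{t\wedge\tau'}f(X_s)\,ds\Big].
\end{align}
Cut off the vector fields outside $\Omega'$, let $P_t$ be the resulting semigroup on $\RR^n$, and extend $w,f$ by zero. Uniformly on the support of $\chi$ we have $\PP_z\{\tau'\leq t\}=o(t)$, and hence $P_tw-w=-\int_0^tP_sf\,ds+o(t)$. The adjoint $P_t^*$ is the Feynman--Kac semigroup of the modified $L^*$. Thus $P_t^*\chi\to\chi$ and $(P_t^*\chi-\chi)/t\to L^*\chi$ in $L^1$. Multiplying by $\chi/t$, integrating and letting $t\to0$ gives $\int wL^*\chi=-\int f\chi$.

(iii) The function $h$ satisfies \eqref{eqn:mart} with $f=0$, so $Lh=0$ in distributions by the same argument. Hence $h$ agrees almost everywhere with a smooth solution $\tilde h$. By It\^o's formula, $e=h-\tilde h$ also satisfies \eqref{eqn:mart} with $f=0$. By (i), $\PP_z\{t<\tau',\,e(X_t)\neq0\}=0$ for almost every $t$. For these $t$ we get $|e(z)|\leq C\PP_z\{\tau'\leq t\}$, and so $e=0$.
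\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hor}]
We decrease $r_0$ and $\theta$ finitely many times without further comment. Property (A1), with $N=n\kappa$, follows from \eqref{eqn:volume}.

Fix $\Phi=\Phi_{x,r}$, and let $Y_0=\Phi^*(r^2V_0)$ and $Y_i=\Phi^*(rV_i)$ for $i\geq1$. A path of the kind defining $d(x,y)<\epsilon r$, with $\epsilon\leq1$, has speed at most $C\epsilon$ in the chart. Hence
\begin{align}
\label{eqn:chart}
B(x,\theta r)\subset\Phi(\tfrac12\BB)\qquad\text{and}\qquad|\Phi^{-1}(y)|\leq Cd(x,y)/r\quad\text{for }y\in B(x,\theta r).
\end{align}
For a fixed smooth function $g$, the functions $g\circ\Phi$ are bounded in each $C^k(\BB)$, since this is true of their iterated derivatives along the uniformly spanning fields $\Phi^*(r^{d_j}Z_j)$.

\emph{Properties} (A3) \emph{and} (A4). The pullbacks of $r^2L$ satisfy the hypotheses of Theorem~\ref{thm:sub}. By \eqref{eqn:adjoint}, so do those of $r^2L^*$, because their drift differs from $-Y_0$ by a combination of $Y_1,\ldots,Y_m$ with uniformly smooth coefficients. Both properties, with $\alpha=1$, now follow from Lemma~\ref{lem:weak}, \eqref{eqn:chart} and the bound on $\det D\Phi$. Note that (A3) is trivial for $y\notin B(x,\theta r)$.

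\emph{Property} (A2). At the origin of the chart, every commutator is bounded by $C\max_{0\leq i\leq m}|Y_i(0)|$. So this maximum is bounded below. It follows that the quantity in \eqref{eqn:barrier}, computed for $\tilde L=\frac12\sum_{i\geq1}Y_i^2+Y_0$, is bounded below as well. The corresponding $\psi$ thus satisfies $\tilde L\psi\geq c$ on a ball of fixed radius, which contains $\Phi^{-1}(B(x,\theta r))$. Dynkin's formula gives $\EE_z\tau_{B(x,\theta r)}\leq Cr^2$. Replace $r$ by $r/\theta$.

\emph{Property} (A5). Transporting a fixed cutoff by $\Phi$ gives $\chi\in C_c^\infty(B(x,r))$ with
\begin{align}
\label{eqn:cutoff}
0\leq\chi\leq1,\qquad\chi=1\text{ on }B(x,\theta r),\qquad|L\chi|+|L^*\chi|\leq Cr^{-2}.
\end{align}
By Lemma~\ref{lem:weak}(ii), $\int f=\int\chi f=-\int(G_{B(x,r)}f)\,L^*\chi\leq Cr^{-2}|B(x,r)|$.

\emph{Property} (A6). Fix a nonnegative $\phi\in C_c^\infty(D)$ which is positive on the closure of $B(0,r_0)$. The measure $E\mapsto\int\phi\,G\one_E\,dz$ solves $L^*v=-\phi$, so it has a smooth density $v\geq0$. At a zero of $v$ we would have $L^*v\geq0$. Hence $v>0$ where $\phi>0$, and $v\asymp1$ on $B(0,r_0)$. Now $\int vf'=\int\phi\,Gf'\leq\int\phi\,Gf=\int vf$.

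\emph{Property} (A7). If $Q\geq3$, then (A5) gives $\Cp(B(0,s))\leq Cs^{Q-2}$. In general, the argument for (A5) shows that
\begin{align}
\label{eqn:capchi}
\Cp(U)\leq\int|L^*\chi|\,dy\qquad\text{if }U\text{ is open, }\chi\in C_c^\infty(D)\text{ and }\chi\geq\one_U.
\end{align}
If $Q=2$, make a linear change of variables so that $a(0)$ is the $2\times2$ identity. Let $\ell_s(y)=-\log(|y|^2+s^2)$, and let $\eta\geq0$ be a fixed cutoff with small support, equal to $1$ near $0$. Then $\int|\Delta\ell_s|=4\pi$ and $L^*\ell_s=\frac12\Delta\ell_s+O(|y|^{-1})$. So $\chi=\eta\ell_s/\log(1/(2s^2))$ in \eqref{eqn:capchi} gives $\Cp(\{|y|<s\})\leq C/\log(1/s)$.
\end{proof}

\subsection{Parabolic equations with measurable coefficients}
Let $n=p+1$ with $p\geq1$, and write points of $D=\RR^n$ as $z=(z',s)$. Consider $\partial_s-\dv(a(z',s)\nabla)$, where the $p\times p$ matrix $a$ is bounded, measurable and uniformly elliptic, but not necessarily symmetric.

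By Aronson \cite{Aro}, there is a fundamental solution $\Gamma(z;y)$ with the following properties. It vanishes unless $t=s_z-s_y>0$. It integrates to $1$ in each of $z'$ and $y'$, satisfies the Chapman--Kolmogorov identity, and lies between two functions of the form $Ct^{-p/2}e^{-c|z'-y'|^2/t}$. As a function of $y\neq z$, it is a continuous weak solution of the adjoint equation. It therefore defines a transient Feller process with continuous paths, whose last coordinate decreases at unit speed and whose Green function is $\Gamma$.

\begin{theorem}
\label{thm:rough}
Conclusions \emph{(i)} and \emph{(ii)} of Theorem~\ref{thm:main} hold for this process, with $u=\Gamma(0;\cdot)$.
\end{theorem}

\begin{proof}
We check the local estimates for $d(z,y)=\max\{|z'-y'|,|s_z-s_y|^{1/2}\}$. Here $|B(x,r)|=cr^Q$ with $Q=p+2$, and (A1) and (A2) are clear. Property (A4) is the local boundedness and H\"older continuity of weak solutions of the adjoint equation \cite{Mos}. Property (A6) holds with $C=1$, because $\int Gf(z',s)\,dz'=\int f$ whenever $s\geq r_0^2$.

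For the rest we use the lower bound for the killed kernel, as in \cite{FS}. Let $\tau=\tau_{B(x,r)}$, and let $z,y\in B(x,2\theta r)$ with $s_z-s_y\geq\theta^2r^2$. The transition density from $z$ to $y$ of the process killed at time $\tau$ is $\Gamma(z;y)-\EE_z\Gamma(X_\tau;y)$. The first term is at least $c(\theta r)^{-p}$ and the second is at most $Cr^{-p}$, with $c,C$ independent of $\theta\leq\frac14$. For a suitable fixed $\theta$, the density is therefore at least $cr^{-p}$.

Evaluating $G_{B(x,r)}f$ at $(x',s_x+2\theta^2r^2)$ now gives (A5), and (A7) follows from (A5). The same bound shows that the laws of the killed process started from any two points of $B(x,\theta r)$, observed on reaching the time level $s_x-2\theta^2r^2$, have a common part of mass at least $c$. Apply this with $r$ replaced by $\rho\leq r/2$. The oscillation over $B(x,\theta\rho)$ of the function $h$ in (A3) is then at most $1-c$ times its oscillation over $B(x,2\rho)$. Iterating gives (A3), and Theorem~\ref{thm:abstract} applies.
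\end{proof}

\section{Practical criteria for regular points}
\label{sec:practical}

\subsection{Polynomial drift and additive noise}
Consider \eqref{eqn:poly} with arbitrary $P$ and $\sigma$. Let $\mathfrak L$ be the Lie algebra generated by $P$ and the columns of $\sigma$, and let $\ell=\dim\mathfrak L(0)$. Since the fields are analytic, Nagano's theorem \cite{Nag} provides an $\ell$-dimensional analytic submanifold $\mathscr M\ni0$ whose tangent space at each $y\in\mathscr M$ is $\mathfrak L(y)$. When $\ell\geq2$, let $D$ be a coordinate patch of $\mathscr M$ around $0$, small enough for transience. We form $u$ and $\Cp$ in these coordinates, and fix a neighborhood $D'$ of $0$ which is relatively compact in $D$.

\begin{theorem}
\label{thm:poly}
Let $X$ solve \eqref{eqn:poly} and let $A\subset\RR^n$ be any Borel set. If $\ell\geq2$, then $0$ is regular for $A$ if and only if
\[
\sum_{k\geq0}\lambda^k\Cp\big((A\cap D')_k\big)=\infty.
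\]
If $\ell=1$ and $\sigma\neq0$, then $0$ is regular for $A$ if and only if it lies in the closure of $A\cap\mathscr M$. In the remaining cases $\sigma=0$ and the path is deterministic.
\end{theorem}

\begin{proof}
The fields are tangent to $\mathscr M$, so the equation can be solved on $\mathscr M$. By uniqueness, $X_t\in\mathscr M$ up to a positive stopping time. The restricted fields satisfy H\"ormander's condition on $\mathscr M$, so Theorem~\ref{thm:main} applies when $\ell\geq2$. If $\ell=1$ and $\sigma\neq0$, then $X$ is a nondegenerate diffusion on a line segment. On each time interval $(0,t]$ it visits every point of some neighborhood of $0$ in the segment.
\end{proof}

The same proof applies to \eqref{eqn:SDE} with real analytic vector fields whenever $\ell\geq2$.

\subsection{A volume test and a rate}
From now on $X$ is as in Theorem~\ref{thm:main} or Theorem~\ref{thm:rough}, and $Q\geq3$. This excludes only planar operators which are elliptic at $0$. We first record the usual upper bounds for the Green function (compare \cite{NSW}).

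\begin{lemma}
\label{lem:green}
Suppose $x\in B(0,r_0/2)$ satisfies $|B(x,s)|\leq C(s/r)^3|B(x,r)|$ for $s\leq r\leq r_0$. Then, for $r\leq r_0/2$:
\begin{itemize}
\item[(i)] $G\one_{B(x,r)}\leq Cr^2$ on $D$.
\item[(ii)] $G(z,y)\leq Cr^2/|B(x,r)|$ if $z\notin B(x,r)$ and $y\in B(x,\theta r)$.
\item[(iii)] $G(x,y)\leq Cr^2/|B(x,r)|$ if $d(x,y)=r$.
\end{itemize}
\end{lemma}

The hypothesis holds at $x=0$. By \eqref{eqn:volume}, it holds uniformly in $x$ when $n\geq3$.

\begin{proof}
Let $m(r)=\sup G\one_{B(x,r)}$. By (A4), $G(z,y)\leq Cm(r)/|B(x,r)|$ for $z,y$ as in (ii). Stopping at the exit from $B(x,r)$ and using (A2), we get
\[
m(\epsilon r)\leq Cr^2+C\epsilon^3m(r)\qquad\text{for }\epsilon\leq\theta.
\]
Fix $\epsilon$ with $C\epsilon\leq\frac12$. Then $m(\epsilon r)/(\epsilon r)^2\leq C\epsilon^{-2}+\frac12m(r)/r^2$, and iteration from $r_0$ proves (i), and hence (ii). For (iii), (A4) on $B(y,r)$ gives $G(x,y)\leq Cm(2r)/|B(y,r)|$. By (A1), $|B(y,r)|\geq c|B(y,2r)|\geq c|B(x,r)|$.
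\end{proof}

\begin{corollary}[Volume test]
\label{cor:volume}
If $A$ is a Borel set, relatively compact in $D$, and
\begin{align}
\label{eqn:voltest}
\int_AG(0,y)^{Q/(Q-2)}\,dy=\infty,
\end{align}
then $0$ is regular for $A$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:green}(iii), $A_k\subset B(0,r_k)$ for large $k$, where $r_k=C\lambda^{-k/(Q-2)}$. For compact $K\subset A_k$, Lemma~\ref{lem:green}(i) shows that $f=cr_k^{-2}\one_K$ satisfies $Gf\leq1$. Hence $\Cp(A_k)\geq cr_k^{-2}|A_k|$, and $\lambda^k\Cp(A_k)\geq c\int_{A_k}u^{Q/(Q-2)}$. So the Wiener series diverges.
\end{proof}

\begin{remark}
When $Q\geq3$, Corollary~\ref{cor:volume}, applied on $\mathscr M$, already contains \cite[Theorem 8.1]{FH}. As its proof shows, the hypotheses of that theorem give $p_0=\liminf_{t\to0}\PP_0\{X_t\in A\}>0$. By \eqref{eqn:cutoff} and Dynkin's formula, $\PP_0\{\tau_{B(0,\Lambda r)}\leq r^2\}\leq C\Lambda^{-2}$. Fixing $\Lambda$ large, we get $\int_{A\cap B(0,\Lambda r)}u\geq p_0r^2/4$ for small $r$. By H\"older's inequality, the integral of $u^{Q/(Q-2)}$ over $A\cap B(0,\Lambda r)$ stays bounded below as $r\to0$. This forces \eqref{eqn:voltest}.
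\end{remark}

The two-sided bound \eqref{eqn:twosided} also gives a rate at regular points. For the heat equation, an estimate of this kind is due to Kim \cite{Kim}; see also \cite{JKL}.

\begin{theorem}
\label{thm:rate}
There are $C,c,r_*>0$ such that, for all Borel $A\subset B(0,r_*)\setminus\{0\}$ and all $z\in B(0,r_*)$,
\[
1-h_A(z)\leq C\exp\big(-c\,\W(A\setminus B(0,d(0,z)))\big).
\]
\end{theorem}

\begin{proof}
We may assume that $A$ misses $B(0,d(0,z))$. The set function $\W'(E)=\sum_kh_{E_k}(0)$ is countably subadditive, and $\W\leq\W'\leq\lambda\W$. On an annulus $B(0,2r)\setminus B(0,r)$ we have $u\leq Cr^{2-Q}$, and the annulus has capacity at most $Cr^{Q-2}$. So its $\W'$-value is at most a constant $C_1$.

Starting from the outside, group the dyadic pieces of $A$ into consecutive blocks, closing a block as soon as its $\W'$-value reaches $\lambda$. Each block has $\W'$-value at most $\lambda+C_1$, and any remainder has value at most $\lambda$. So there are at least $c\W(A)-1$ blocks. Consider the first $l$ of them, for any finite $l\geq1$ not exceeding their number. The $i$th lies in $B(0,R_i)\setminus B(0,R_{i+1})$, where $R_{i+1}\leq R_i/2$, and $d(0,z)<R_l$. By \eqref{eqn:twosided}, the $i$th block contains a compact set $K_i$ with $h_{K_i}(0)\geq c_1$, a fixed constant.

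Let $M$ be a large integer, $M<i\leq l-M$ and $d(0,y)\leq R_{i+M}$. By (A3) on $B(0,R_{i+1})$, we have $h_{K_i}(y)\geq c_1-C2^{-\alpha M}$. By Lemma~\ref{lem:cap} and Lemma~\ref{lem:green}(ii), $h_{B(0,R_i)}\leq C2^{-M}$ outside $B(0,R_{i-M})$. Fix $M$ so large that, from each such $y$, the path visits $K_i$ before leaving $B(0,R_{i-M})$ with probability at least $c_1/2$. Applying this successively for $i=l-M,l-3M,\ldots$, the strong Markov property gives $1-h_A(z)\leq(1-c_1/2)^{l/(2M)-1}$.
\end{proof}

We finish with a nonlinear example in which the Wiener series can be evaluated.

\begin{example}
\label{ex:cusp}
On $D=\RR^3$, consider
\[
dX^1=dB^1,\qquad dX^2=dB^2,\qquad dX^3=X^1X^2\,dt.
\]
Up to a sign, these are the first three equations of the small-time limit of the Lorenz '96 model in \cite{FH}. Let $\varphi:(0,1]\to(0,\frac13)$ be continuous and nondecreasing with $\varphi(0+)=0$, and define the cusp
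\[
\mathscr O=\{x:0<x^1<1,\ |x^2|<x^1\varphi(x^1),\ |x^3|<(x^1)^4\varphi(x^1)^3\}.
\]
The rescaled copies of $\mathscr O$ collapse onto a half-line, so the criterion of \cite{FH} does not apply. We claim that
\begin{align}
\label{eqn:cusp}
0\text{ is regular for }\mathscr O\quad\Longleftrightarrow\quad\int_0^1\varphi(s)^2\,\frac{ds}s=\infty.
\end{align}
For instance, if $\varphi(s)=\frac14(\log(e/s))^{-\gamma}$, then $0$ is regular exactly when $\gamma\leq\frac12$.

The process and the metric (with $\kappa=4$) scale under $\delta_s(x)=(sx^1,sx^2,s^4x^3)$, and $Q=6$. Applying Lemma~\ref{lem:green}(i) in a small domain and dilating shows that $X$ is transient in $\RR^3$. By scaling, the lemma then holds on all bounded sets, and
\[
u\circ\delta_s=s^{-4}u,\qquad\Cp(\delta_sE)=s^4\Cp(E).
\]
Given $B^1$, the vector $(X^2_t,X^3_t)$ is almost surely a nondegenerate Gaussian. Representing $B^1$ by a bridge and its endpoint and using Fatou's lemma, we see that $X_t$ has a positive, lower semicontinuous density. So $u>0$ off the origin.

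Let $\mathscr O^j=\mathscr O\cap\{2^{-j}\leq x^1<2^{1-j}\}$ for $j\geq1$. Then $u\asymp16^j$ on $\mathscr O^j$. Each $\mathscr O^j$ thus meets boundedly many level shells, and conversely. By Lemma~\ref{lem:cap}, the Wiener series diverges if and only if $\sum_j\Cp(\delta_{2^j}\mathscr O^j)$ does. Writing $S_\epsilon=[1,2)\times(-\epsilon,\epsilon)\times(-\epsilon^3,\epsilon^3)$, we have
\[
S_{\varphi(2^{-j})}\subset\delta_{2^j}\mathscr O^j\subset S_{3\varphi(2^{1-j})}.
\]
So \eqref{eqn:cusp} follows once we show $\Cp(S_\epsilon)\asymp\epsilon^2$ for $\epsilon\leq1$.

A product cutoff adapted to $S_\epsilon$ has $|L^*\chi|\leq C\epsilon^{-2}$ on a set of volume $C\epsilon^4$. Hence \eqref{eqn:capchi} gives $\Cp(S_\epsilon)\leq C\epsilon^2$. For the reverse bound, let $z$ lie in the closure of $S_\epsilon$. The fields $\partial_1$, $\partial_2$ and $x^1\partial_3$ have weights $1$, $1$ and $3$, so $|B(z,\rho)|\geq c\rho^5$ by \eqref{eqn:volume}. Also $|S_\epsilon\cap B(z,2\rho)|\leq C\rho\epsilon^4$. Lemma~\ref{lem:green} then gives
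\[
G\one_{S_\epsilon}(z)\leq C\epsilon^2+C\sum_{i\geq0}(2^i\epsilon)^{-3}\,(2^i\epsilon)\,\epsilon^4\leq C\epsilon^2.
\]
By the strong Markov property this bound holds for all $z$. Therefore $\Cp(S_\epsilon)\geq c\epsilon^{-2}|S_\epsilon|\geq c\epsilon^2$.
\end{example}

\end{document}
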